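\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\def\C{\mathbb C}
\def\cF{\mathcal F}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}

\begin{document}
\title[Iitaka fibrations of irregular varieties]{Albanese fibers and Iitaka fibrations of irregular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E05, 14E30, 14F17}
\keywords{Iitaka fibration, pluricanonical maps, generic vanishing}

\begin{abstract}
For a smooth projective variety $X$ of non-negative Kodaira dimension, we bound the multiple of $K_X$ needed to induce the Iitaka fibration in terms of the Albanese fiber dimension alone. We then determine the best uniform multiple when the Albanese fibers are curves or surfaces. It is $12$ for curves and $2^5\cdot3^3\cdot5^2\cdot7\cdot11\cdot13\cdot17\cdot19$ for surfaces, whatever the dimension of $X$.
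\end{abstract}
\maketitle

\section{Introduction}

This article concerns the Iitaka fibrations of complex irregular varieties. Chen and Hacon \cite{CH1,CH2} discovered that the pluricanonical systems of such varieties can satisfy bounds which do not involve the dimension.

Throughout, $X$ is a smooth projective variety with $\kappa(X)\geq0$, the map $a:X\to A$ is its Albanese morphism, and $F$ is a component of a very general fiber of $a$ over its image. The number $\dim F$ is the \emph{Albanese fiber dimension} of $X$. When it is zero, there is a bound valid in every Kodaira dimension.

\begin{theo}[Jiang--Lahoz--Tirabassi \cite{JLT}, improving \cite{CH1}]
If $X$ has maximal Albanese dimension, then $|4K_X|$ induces the Iitaka fibration.
\end{theo}

For fibers of positive dimension, the work following \cite{CH2} has concentrated on varieties of general type.

\begin{theo}[Jiang--Sun \cite{JS}; Jiang \cite{J}]
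Suppose that $X$ is of general type. If $F$ is a curve, then $|4K_X|$ is birational. If $F$ is a surface with $p_g>0$ and $q=0$, then $|5K_X|$ is birational.
\end{theo}

Outside maximal Albanese dimension and general type, the bounds known to us either concern a fixed dimension or depend on it. They include the sharp results of Liu and Wang \cite{LW} on irregular threefolds of Kodaira dimension two, and the recent proof of the effective Iitaka fibration conjecture \cite{O3}.

Our first main result removes the dependence on $\dim X$. We call
$$b(X):=\gcd\{m>0\mid H^0(X,mK_X)\neq0\}$$
the \emph{index} of $X$.

\begin{theo}\label{main}
For every $k\geq0$ there is a positive integer $m_k$ with the following property. If $\kappa(X)\geq0$ and $X$ has Albanese fiber dimension at most $k$, then
\begin{itemize}
\item[(1)] $|m_kK_X|$ induces the Iitaka fibration;
\item[(2)] for $m\geq m_k$, the system $|mK_X|$ induces the Iitaka fibration if and only if $b(X)$ divides $m$.
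\end{itemize}
Moreover, the indices of these varieties are exactly the indices of irregular $(k+1)$-folds of Kodaira dimension zero.
\end{theo}

For $k=1$, the bounds of Enriques and of Katsura--Ueno \cite{KU} for surfaces turn out to hold in all dimensions.

\begin{theo}\label{curve}
If $\kappa(X)\geq0$ and $F$ is a curve, then $|12K_X|$ induces the Iitaka fibration. So does every non-empty system $|mK_X|$ with $m\geq14$. Neither number can be lowered, in any dimension $\geq2$.
\end{theo}

For $k=2$, the answer is the number
$$N:=2^5\cdot3^3\cdot5^2\cdot7\cdot11\cdot13\cdot17\cdot19$$
which Kawamata \cite{Ka2} and Morrison \cite{Mo} obtained for threefolds of Kodaira dimension zero.

\begin{theo}\label{surface}
Let $n\geq3$ and $m\geq1$. The system $|mK_X|$ induces the Iitaka fibration of every $n$-fold $X$ with $\kappa(X)\geq0$ and Albanese fiber dimension two if and only if $N$ divides $m$.
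\end{theo}

These bounds cannot be read off from the pluricanonical maps of $F$: the examples which force $N$ have $K_F\sim0$. What matters is $F$ together with the action of a finite abelian group. The three theorems follow from one criterion, Theorem \ref{criterion}, on the invariant pluricanonical forms of $F$. It requires none of the hypotheses on $V^0(K_X)$ or on the Hodge theory of $F$ which appear in \cite{J}.

\begin{rema}
Theorems \ref{curve} and \ref{surface} use only results established before 2026. The same holds for Theorem \ref{main} when $k\leq3$ or when $F$ is of general type. Its remaining cases use the recent preprints \cite{O1,O2,O4}, through statements (G) and (E) of Subsection \ref{setup}. We do not obtain an explicit $m_k$ for $k\geq3$. In particular, we do not settle the conjecture of M. Chen and Z. Jiang on the exact canonical stability index of irregular varieties (see \cite[\S1.1]{LW}).
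\end{rema}

\section{The structure of $X$}

\subsection{Notation}
For a smooth projective variety $V$ with $\kappa(V)\geq0$, we put $R_m(V)=H^0(V,mK_V)$. Let $I(V)\subset\C(V)$ be the field of ratios of pluricanonical forms of equal degree. A space of sections of a line bundle \emph{generates} a field if it is nonzero and the ratios of its elements generate that field over $\C$. Thus $|mK_V|$ induces the Iitaka fibration exactly when $R_m(V)$ generates $I(V)$. If a finite group $\Gamma$ acts on $V$, taking norms of denominators shows that $I(V)^\Gamma$ consists of the ratios of invariant forms.

A coherent sheaf $\cF$ on an abelian variety $B$ is IT$^0$ if $H^i(B,\cF\otimes P)=0$ for all $i>0$ and all $P\in\widehat B:=\Pic^0(B)$. By \cite[Proposition 2.13]{PP}, it is then continuously globally generated. In particular,
\begin{equation}\label{cgg}
\bigoplus_{P\in\widehat B}H^0(B,\cF\otimes P)\otimes P^{-1}\longrightarrow\cF\quad\text{is surjective.}
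\end{equation}

We shall need $X$ to have a good minimal model. This is known if $F$ is of general type \cite{BC}. It is also known if $\dim F\leq3$. Indeed, the Albanese map of a very general Iitaka fiber is then a fibration of relative dimension at most three. By the two main results of Lai \cite{La}, first this Iitaka fiber and then $X$ has a good minimal model.

\subsection{Splitting off an abelian factor}
The following splitting goes back to Kawamata \cite{Ka1} when $\kappa(X)=0$. In general it is essentially due to Chen, Church and Hao \cite[Theorem 4.4]{CCH}. We give a proof because we also need to keep track of the Albanese fibers.

\begin{prop}\label{split}
Assume that $X$ has a good minimal model. There exist a smooth projective variety $Z$, abelian varieties $K$ and $B$, a finite subgroup $\Lambda\subset K$ acting on $Z$, and a $\Lambda$-invariant morphism $h:Z\to B$ such that
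\begin{itemize}
\item[(1)] $X$ is birational to $(Z\times K)/\Lambda$, so that $R_m(X)=R_m(Z)^\Lambda$ and $I(X)=I(Z)^\Lambda$;
\item[(2)] the components of general fibers of $h$ are birational to those of $a$;
\item[(3)] $h_*\omega_Z^m$ is IT$^0$ for all $m\geq2$.
\end{itemize}
\end{prop}

\begin{proof}
Let $X_0\to Y$ be the Iitaka fibration of a good minimal model, and let $G$ be its generic fiber, defined over $L=\C(Y)$. As $X_0$ has rational singularities, $a$ is a morphism on $X_0$.

Over $\overline L$, the variety $G$ has canonical singularities and torsion canonical class. By \cite[Theorem 8.3]{Ka1}, its Albanese morphism is surjective and becomes a product after an isogeny of the base. Constant vector fields on the base lift to this product. Averaging over the covering group, we see that they lift to $G$. Hence $\Aut^0(G)$ acts transitively, by translations, on the Albanese variety of $G$. Since $G$ is not uniruled, $\Aut^0(G)$ is an abelian variety.

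We obtain a homomorphism $\tau:\Aut^0(G)\to A_L$ such that $a(\sigma x)=a(x)+\tau(\sigma)$, and $a(G)$ is a torsor under its image. Abelian subvarieties are rigid, so this image is $K_L$ for an abelian subvariety $K\subset A$. Let $\pi:A\to B:=A/K$ be the quotient. Then $\pi\circ a$ factors rationally through $Y$, and the universal properties identify $B$ with the Albanese variety of a resolution of $Y$.

Poincar\'e reducibility over $L$ gives $u:K_L\to\Aut^0(G)$ with $\tau\circ u=[n]$ for some $n>0$. This is a birational action of $K$ on $X$. By Weil's regularization theorem, followed by equivariant completion and resolution, we may assume that the action is regular. It satisfies $a(t\cdot x)=a(x)+nt$.

Choose a homomorphism $p:A\to K$ whose restriction to $K$ is an isogeny. By equivariance, $p\circ a$ is smooth and surjective. Let $Z$ be a component of its fiber over $0$, and let $\Lambda\subset K$ be the stabilizer of $Z$, a finite group. The action map $Z\times K\to X$ identifies $X$ with $(Z\times K)/\Lambda$. Translations preserve the volume form of $K$, so (1) follows.

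Put $h=\pi\circ a|_Z$. The variety $Z$ is a union of components of fibers of $a$, its translates cover $X$, and $\pi$ is finite on $\ker p$. This gives (2).

Finally, \cite[Theorem D]{LPS} states that for $m\geq2$,
$$a_*\omega_X^m\simeq\bigoplus_i\alpha_i\otimes\pi^*\cF_i,$$
with $\alpha_i\in\Pic^0(A)$ and with $\cF_i$ IT$^0$ on $B$. For $Q\in\Pic^0(A)$, the sheaf $\pi_*(\alpha_i\otimes Q)$ is zero or belongs to $\Pic^0(B)$. Hence $\pi_*a_*(\omega_X^m\otimes a^*Q)$ is IT$^0$. The cover $Z\times K\to X$ is pulled back from $K\to K/\Lambda$, so $h_*\omega_Z^m$ is a direct sum of sheaves of this form.
\end{proof}

\section{Pluricanonical maps of $X$ and invariant forms on $F$}

We keep the notation of Proposition \ref{split}. Fix a countable algebraically closed field $k_0\subset\C$ over which $Z$, $h$ and the action of $\Lambda$ are defined. A complex point of $Z$ is \emph{generic} if it lies in no proper closed subset defined over $k_0$.

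From now on, $F$ is the component of a fiber of $h$ through a generic point, and $\Gamma\subset\Lambda$ is its stabilizer. All such pairs $(F,\Gamma)$ are conjugate under $\Aut(\C/k_0)$, so the choice will not matter. Since $h$ is invariant, the isomorphism $\omega_Z|_F\simeq\omega_F$ is $\Gamma$-equivariant. In particular,
\begin{equation}\label{restrict}
R_m(X)\neq0\ \Longrightarrow\ R_m(F)^\Gamma\neq0.
\end{equation}
Let $D_m(F)\subset R_m(F)$ be the span of the products of three pluricanonical forms, each of degree at least two.

\begin{theo}\label{criterion}
Assume that $X$ has a good minimal model. If $D_m(F)^\Gamma$ generates $I(F)^\Gamma$, then $|mK_X|$ induces the Iitaka fibration.
\end{theo}

The three factors need not be invariant, and none of the three systems need induce the Iitaka fibration. This freedom is what yields the sharp constants of Theorem \ref{curve}.

The proof rests on the next lemma, which is modeled on Lefschetz's proof that the cube of an ample line bundle on an abelian variety is very ample. The use of products of twisted sections on irregular varieties comes from \cite{CH1,CH2,PP}.

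\begin{lemm}\label{ratio}
For $i=1,2,3$, let $L_i$ be a line bundle on $Z$ and let $\cF_i\subset h_*L_i$ be an IT$^0$ subsheaf. Let $x,y$ be points at which the three maps $h^*\cF_i\to L_i$ are surjective, and trivialize the $L_i$ at these points. Suppose that there is $c\in\C^*$ such that
\begin{equation}\label{prod}
(s_1s_2s_3)(y)=c\,(s_1s_2s_3)(x)
\end{equation}
whenever $s_i\in H^0(B,\cF_i\otimes P_i)$ and $P_1+P_2+P_3=0$ in $\widehat B$.

Then $h(x)=h(y)$. Moreover, $c=c_1c_2c_3$ for constants $c_i$ such that $s(y)=c_is(x)$ for every germ $s$ of $\cF_i$ at $h(x)$.
\end{lemm}

\begin{proof}
For $w\in B$, let $\cP_w$ be the corresponding line bundle on $\widehat B$. The spaces $H^0(B,\cF_i\otimes P)$ form a vector bundle $\mathcal V_i$ on $\widehat B$. Evaluation defines maps
$$e_{i,x}:\mathcal V_i\to\cP_{h(x)},\qquad e_{i,y}:\mathcal V_i\to\cP_{h(y)},$$
which are nonzero by (\ref{cgg}).

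Let $\Sigma\subset\widehat B^3$ be the subgroup of triples with sum zero, with its projections $p_1,p_2,p_3$. At a general point of $\Sigma$, equation (\ref{prod}) is an equality of nonzero decomposable tensors
$$e_{1,y}\otimes e_{2,y}\otimes e_{3,y}=c\,e_{1,x}\otimes e_{2,x}\otimes e_{3,x}.$$
Their factors are therefore proportional. Thus $e_{i,y}=\rho_ie_{i,x}$ for a nonzero rational section $\rho_i$ of $\mathcal N=\cP_{h(y)-h(x)}$. Under the natural trivialization of $\bigotimes p_i^*\mathcal N$, we have $\prod p_i^*\rho_i=c$. Taking divisors gives
$$p_1^*\mathrm{div}(\rho_1)+p_2^*\mathrm{div}(\rho_2)+p_3^*\mathrm{div}(\rho_3)=0.$$

Any two of the $p_i$ identify $\Sigma$ with $\widehat B\times\widehat B$. So no two of these terms have a common component, and all three vanish. It follows that $\mathcal N$ is trivial, that is, $h(x)=h(y)$, and that each $\rho_i$ is a constant $c_i$. The assertion on germs now follows from (\ref{cgg}).
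\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
We must show that $R_m(Z)^\Lambda$ generates $I(Z)^\Lambda$. Let $x\in F$ be a generic point of $Z$, and put $w=h(x)$. Then $F$ is defined over the algebraic closure $k_1\subset\C$ of $k_0(w)$. By counting transcendence degrees, every generic point of $Z$ lying on $F$ is a generic point of $F$ over $k_1$.

\medskip\noindent{\bf Step 1. Lifting eigenforms.}

As $\Gamma$ is abelian, $D_m(F)^\Gamma$ is spanned by products $t_1t_2t_3$ of nonzero eigenforms $t_i\in R_{m_i}(F)$, defined over $k_1$, where $m_i\geq2$ and the three characters have trivial product. Fix such a product. Extend the first two characters to characters $\chi_1,\chi_2$ of $\Lambda$, and put $\chi_3=(\chi_1\chi_2)^{-1}$. Let $\cF_i$ be the $\chi_i$-eigensheaf of $h_*\omega_Z^{m_i}$. It is IT$^0$ by Proposition \ref{split}.

The form $t_i$ extends uniquely to a $\chi_i$-eigenform on the disjoint union $\Lambda F$ of the translates of $F$. Extend it by zero on the other components of $h^{-1}(w)$. By generic base change, the resulting form $\tilde t_i$ is the value of a germ of $\cF_i$ at $w$.

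In particular $\cF_i\neq0$. As $\cF_i$ is defined over $k_0$, the map $h^*\cF_i\to\omega_Z^{m_i}$ is surjective at all generic points. The products $s_1s_2s_3$ of Lemma \ref{ratio} belong to $R_m(Z)^\Lambda$. Since $h^0(B,\cF_i\otimes P)$ is independent of $P$, and nonzero by (\ref{cgg}), we get $R_m(Z)^\Lambda\neq0$.

\medskip\noindent{\bf Step 2. Points which are not separated.}

Let $y$ be a generic point having the same image as $x$ under $R_m(Z)^\Lambda$. Then there is $c\in\C^*$ with $s(y)=cs(x)$ for all $s\in R_m(Z)^\Lambda$. Lemma \ref{ratio} gives $h(y)=w$ and
$$\tilde t_1(y)=c_1t_1(x)\neq0.$$
Hence $y\in\Lambda F$. Replacing $y$ by a $\Lambda$-translate does not change the value of any invariant function, so we may assume $y\in F$.

We now apply the lemma, with this $y$, to each of the products of Step 1. The constant $c$ is the same for all of them. Therefore $t(y)=ct(x)$ for every $t\in D_m(F)^\Gamma$. By hypothesis, $x$ and $y$ then give the same value to every element of $I(F)^\Gamma$ defined over $k_1$. An element of $I(Z)^\Lambda$ defined over $k_0$ restricts to such a function, so it also takes the same value at $x$ and $y$.

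\medskip\noindent{\bf Step 3. Conclusion.}

Evaluation at $x$ embeds $k_0(Z)$ in $\C$. Let $J\subset k_0(Z)$ be the subfield generated over $k_0$ by the ratios from $R_m(Z)^\Lambda$, and let $\varphi\in I(Z)^\Lambda$ be defined over $k_0$. For $\sigma\in\Aut(\C/J)$, Step 2 applies to $y=\sigma(x)$ and shows that $\sigma$ fixes $\varphi(x)$. The fixed field of $\Aut(\C/J)$ is $J$. Thus $\varphi\in J$, as required.
\end{proof}

\section{$F$ has arbitrary dimension}

In this section we prove Theorem \ref{main}.

\subsection{Set-up}\label{setup}
The numbers $1-1/r$, for integers $r\geq1$, are called \emph{standard}. All pairs are projective with rational boundary. We use the following results.

\begin{itemize}
\item[(A)] \cite[Theorems 1.1 and 1.5]{HMX2}. Fix the dimension and a coefficient set satisfying the descending chain condition. Then the log canonical thresholds of reduced divisors satisfy the ascending chain condition. Moreover, only finitely many coefficients occur in log canonical pairs with $K+\Delta\equiv0$.
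\item[(G)] \cite{O1,O2}. A klt pair with $K+\Delta$ pseudo-effective has a good minimal model.
\item[(E)] \cite{O4}. Given $k$ and a finite set $\Phi\subset\mathbb Q\cap[0,1]$, there is $e>0$ with the following property. If $(V,\Delta)$ is log canonical, of dimension at most $k$, with coefficients in $\Phi$ and $\kappa(K_V+\Delta)\geq0$, then $H^0(V,\lfloor e(K_V+\Delta)\rfloor)$ generates the function field of the base of the Iitaka fibration.
\end{itemize}
In \cite{O4}, statement (E) is given in each fixed dimension $\geq5$. The form above follows by taking products with abelian varieties.

If a finite group $\Gamma$ acts on $F$, we write $(V,\Delta)$ for the quotient $F/\Gamma$ with its branch divisor. This pair is $\mathbb Q$-factorial and klt, its coefficients are standard, and
\begin{equation}\label{quot}
R_m(F)^\Gamma=H^0(V,\lfloor m(K_V+\Delta)\rfloor).
\end{equation}

\subsection{Invariant pluricanonical systems}

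\begin{prop}\label{uniform}
There is $e=e(k)\geq2$ such that $R_e(F)^\Gamma$ generates $I(F)^\Gamma$ for every smooth projective $F$ with $\dim F\leq k$ and $\kappa(F)\geq0$, and every finite group $\Gamma$ acting on $F$.
\end{prop}

For $F$ of general type this is contained in \cite{HMX1}, and for $k\leq3$ in \cite{CHL}. In general we reduce it to (E) by the usual argument with (A).

\begin{proof}
Let $\Delta_j$ be obtained from $\Delta$ by lowering to $1-1/j$ all the coefficients exceeding this value. We claim that
$$\kappa(K_V+\Delta_j)=\kappa(K_V+\Delta)$$
when $j$ is large in terms of $k$. Granting this, the two Iitaka fields coincide, because one contains the other and both are algebraically closed in $\C(V)$. The proposition then follows from (\ref{quot}) and from (E) applied to $(V,\Delta_j)$.

We first prove that $K_V+\Delta_j$ is pseudo-effective. Suppose that there is a counterexample for infinitely many $j$. For each of them, \cite{BCHM} gives a birational contraction $V\dashrightarrow V'$ to a Mori fiber space for $K_V+\Delta_j$. Denoting transforms by primes, write
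$$\Delta_j'=\Delta_0+(1-1/j)S,$$
where $S$ is reduced and the coefficients of $\Delta_0$ are less than $1-1/j$. The pair $(V',\Delta_j')$ is klt. By (A), the pair $(V',\Delta_0+S)$ is log canonical for large $j$.

On a general fiber, $K_{V'}+\Delta_j'$ is negative and $K_{V'}+\Delta'$ is non-negative. Some convex combination is therefore numerically trivial. This gives a log canonical pair on the fiber whose coefficients are standard or lie in $[1-1/j,1)$, and at least one of them lies in that interval. As $j$ varies, these coefficients form an infinite set satisfying the descending chain condition. This contradicts (A).

By (G), the pair $(V,\Delta_j)$ now has a good minimal model $V'$, with Iitaka fibration $V'\to T$. Apply (A) to its general fiber. For large $j$, no component of $\Delta_j'$ with coefficient $1-1/j$ dominates $T$. Hence $\Delta'-\Delta_j'$ is vertical over $T$, and
$$\kappa(K_V+\Delta)\leq\kappa(K_{V'}+\Delta')\leq\dim T=\kappa(K_V+\Delta_j).\qedhere$$
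\end{proof}

Fix $(F,\Gamma)$ and $e$ as in the proposition. After an equivariant modification, $R_e(F)^\Gamma$ defines a morphism $g:F\to T$ onto its image, with $g^*\cO_T(1)\subset\omega_F^e$. We may also assume that $K_F=M+E$, where $M$ is semiample and defines the Iitaka fibration, and $E\geq0$ is an invariant $\mathbb Q$-divisor with simple normal crossing support.

Let $G$ be a component of a very general fiber of $g$, with stabilizer $\Gamma_G$. It is an Iitaka fiber, so $\kappa(G)=0$ and every nonzero form in $R_m(G)$ has divisor $mE|_G$. Consequently, the integers $m>0$ with $R_m(G)^{\Gamma_G}\neq0$ are the multiples of a single integer $\beta$.

\begin{lemm}\label{nonvan}
If $R_m(F)^\Gamma\neq0$, then $\beta\mid m$. Conversely, if $\beta\mid m$ and $m\geq(k+2)e$, then $R_m(F)^\Gamma\neq0$.
\end{lemm}

\begin{proof}
The first assertion follows by restriction to $G$. In particular, $\beta\mid e$.

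For the second, write $m=r+qe$ with $1\leq r\leq e$. Then $\beta\mid r$ and $q\geq k+1$. Consider
$$L=rK_F-\lfloor(r-1)E\rfloor=K_F+(r-1)M+\{(r-1)E\}$$
and $\mathcal G=(g_*\cO_F(L))^\Gamma$. A nonzero element of $R_r(G)^{\Gamma_G}$ has divisor $rE|_G$ and extends to an invariant form on the orbit of $G$. So $\mathcal G\neq0$ by generic base change.

The divisor $L$ is $\mathbb Q$-linearly equivalent to $K_F$ plus a klt boundary. Koll\'ar's vanishing theorem \cite[Theorem 10.19]{Ko} gives $H^i(T,\mathcal G(\ell))=0$ for $i,\ell>0$. Thus $h^0(T,\mathcal G(\ell))$ is, for $\ell\geq1$, a nonzero polynomial of degree at most $k$. It is nonzero for some $\ell\leq k+1$, hence for $\ell=q$. Finally, $H^0(T,\mathcal G(q))\subset R_m(F)^\Gamma$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}\label{proofmain}
The variety $X$ has a good minimal model, by (G) or by the results recalled in Section 2. Let $(F,\Gamma)$ be as in Section 3, and put $m_k=(k+4)e$.

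If $m\geq m_k$ and $\beta\mid m$, then $R_{m-2e}(F)^\Gamma\neq0$ by Lemma \ref{nonvan}. The subspace
$$R_e(F)^\Gamma\cdot R_e(F)^\Gamma\cdot R_{m-2e}(F)^\Gamma\subset D_m(F)^\Gamma$$
then generates $I(F)^\Gamma$. By Theorem \ref{criterion}, $|mK_X|$ induces the Iitaka fibration. If $\beta\nmid m$, then $|mK_X|$ is empty by (\ref{restrict}). Hence $b(X)=\beta$. As $\beta\mid m_k$, this proves (1) and (2).

For the last assertion, note that $\Gamma_G$ acts on the line $R_{b(G)}(G)$ through a cyclic group. Choose $\lambda\in\Gamma_G$ mapping to a generator, and let $\langle\lambda\rangle$ act freely by translations on an elliptic curve $C$. Then $(G\times C)/\langle\lambda\rangle$ is irregular, with Kodaira dimension zero and index $\beta$. Its product with a suitable abelian variety has dimension $k+1$. Conversely, every irregular $(k+1)$-fold has Albanese fiber dimension at most $k$.\qed

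\section{$F$ is a curve or a surface}

Here $X$ has a good minimal model by \cite{La}. For the upper bounds, it suffices to check the hypothesis of Theorem \ref{criterion}. We may assume that $F$ is minimal, and replace $\Gamma$ by its image in $\Aut(F)$.

\subsection{The proof of Theorem \ref{curve}}
If $F$ is elliptic, then $D_m(F)=R_m(F)$ for $m\geq6$, and $\Gamma$ acts trivially on $R_{12}(F)$. Together with (\ref{restrict}), this proves both bounds.

Let $g(F)\geq2$. The canonical ring of $F$ is generated in degrees $\leq3$. From a monomial of degree $m\geq10$ we can remove, twice, a factor of degree between $2$ and $4$. Hence $D_m(F)=R_m(F)$ for $m\geq10$. By (\ref{quot}), it remains to show that
$$d(m):=\deg\lfloor m(K_V+\Delta)\rfloor\geq2g(V)+1\qquad\text{for } m=12\text{ and }m\geq14.$$
This is clear if $g(V)\geq2$. If $g(V)=1$, then $\Delta\neq0$ and $d(m)\geq\lfloor m/2\rfloor$.

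For $V=\mathbb P^1$ we follow the computation of \cite{KU}. Since $\Gamma$ is abelian, each branching order divides the least common multiple of the others. Also $\delta:=\deg(K_V+\Delta)>0$. These two conditions exclude the sequences
$$(2,2,2,r),\quad(2,2,r),\quad(2,3,r),\quad(2,4,r),\quad(3,3,r).$$
They force $r=10$, $12$, $15$ in $(2,5,r)$, $(3,4,r)$, $(3,5,r)$ respectively. The branching orders therefore dominate one of the following sequences.
$$\begin{array}{c|cccccc}
&(2,2,2,2,2)&(2,2,3,3)&(3,4,12)&(4,4,4)&(2,5,10)&(2,6,6)\\ \hline
\delta&1/2&1/3&1/3&1/4&1/5&1/6
\end{array}$$
As $d(m)$ increases with $\Delta$, we need only treat these six. We have
$$d(m)\geq m\delta-\deg\Delta=(m-1)\delta-2.$$
This is positive for $m\geq14$. It is also positive for $m=12$, except in the last case, where $d(12)=2$.

Bielliptic surfaces of indices $3$ and $4$ show that any uniform multiple is divisible by $12$. Next, $\Gamma=\mathbb Z/6\times\mathbb Z/2$ acts on the curve $F:y^2=x^6-1$ with branching orders $(2,6,6)$. Let it act freely by translations on an elliptic curve $C$. The surface $(F\times C)/\Gamma$ has $q=\kappa=1$, and $P_{13}=1$ because $d(13)=0$. Products with abelian varieties give examples in all higher dimensions.\qed

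\subsection{The proof of Theorem \ref{surface}}

\begin{lemm}\label{gt}
If $F$ is a surface of general type, then $R_m(F)^\Gamma$ generates $I(F)^\Gamma$ for $m\geq1201$.
\end{lemm}

\begin{proof}
Put $L=K_V+\Delta$. Xiao's bound $|\Gamma|\leq42^2K_F^2$ \cite{X} gives $L^2\geq42^{-2}$.

Let $C\subset V$ be an irreducible curve through a very general point, and let $C'$ be its preimage in $F$. The components of $C'$ have geometric genus $g_i\geq2$, and $\Gamma$ acts generically freely on $C'$. Adjunction and the Hurwitz bound give
$$(K_F+C')\cdot C'\geq\sum_i(2g_i-2)\geq|\Gamma|/42.$$
Dividing by $|\Gamma|$ and applying the Hodge index theorem, we find
$$L\cdot C+42^2(L\cdot C)^2\geq1/42.$$
Hence $L\cdot C>1/300$.

On a resolution $\nu:\widetilde V\to V$, the nef and big divisor $H=(m-1)\nu^*L$ thus has $H^2>8$, and has degree $>4$ on every curve through a very general point. These inequalities imply that $|K_{\widetilde V}+\lceil H\rceil|$ is birational \cite[Theorem 2.8]{CCCJ}. For standard coefficients, $\lceil(m-1)\Delta\rceil=\lfloor m\Delta\rfloor$. So this system pushes forward into $|\lfloor mL\rfloor|$, and we conclude by (\ref{quot}).
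\end{proof}

\begin{lemm}\label{ell}
If $F$ is a surface with $\kappa(F)=1$, then $R_m(F)^\Gamma$ generates $I(F)^\Gamma$ for every $m\geq10^6$ divisible by $12$.
\end{lemm}

\begin{proof}
Let $F\to C$ be the elliptic fibration. Its discriminant is a $\Gamma$-invariant section of the twelfth power of the Hodge bundle. Kodaira's formula therefore gives an equivariant identification
$$R_m(F)=H^0\big(C,\ mK_C+\lfloor m\Theta\rfloor+\tfrac m{12}J\big).$$
Here $J$ is the polar divisor of the $j$-invariant, and the coefficients of $\Theta$ have the form $1-\frac b{12n}$ with integers $1\leq b\leq12$ and $n\geq1$.

The function $j$ descends to $C/\Gamma$. Passing to this quotient multiplies each $n$ by a ramification index. So $R_m(F)^\Gamma$ has a description of the same form on $C/\Gamma$, and we now use $C,\Theta,J$ for the data on the quotient.

Let $g$ be the genus of $C$, and put $\delta=\deg(K_C+\Theta+\frac1{12}J)>0$. Let $s$ be the number of coefficients of $\Theta$ outside $\frac1{12}\mathbb Z$. Each of them has $n\geq2$ and is at least $13/24$. It suffices to prove that $m\delta-s\geq2g+1$.

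If $g\geq1$, this follows from $\delta\geq\max(1/12,\ 2g-2+s/2)$. If $g=0$ and $s\geq4$, it follows from $\delta\geq13s/24-2\geq s/24$. If $g=s=0$, it follows from $\delta\geq1/12$.

Suppose that $g=0$ and $1\leq s\leq3$. It is enough to show that $\delta>10^{-5}$. Write
$$12\delta=c-\sum_{i=1}^s\frac{b_i}{n_i},\qquad2\leq n_1\leq\dots\leq n_s,$$
where $c$ is a positive integer, and $c\geq12$ if $s=3$. If $s=3$ and $n_2\geq5$, then $12\delta>1$. If $s=2$ and $n_1\geq25$, then $12\delta\geq1/25$.

In the other cases, $c-\sum_{i<s}b_i/n_i$ is a positive rational number with denominator at most $24$. If $n_s\geq312$, we get $12\delta\geq1/24-1/26$. Otherwise $12\delta\geq1/(24\cdot312)$. In every case $\delta>10^{-5}$.
\end{proof}

Now let $N\mid m$. If $\kappa(F)>0$, Lemmas \ref{gt} and \ref{ell} apply to $m/3$. Since $D_m(F)^\Gamma$ contains the products of three elements of $R_{m/3}(F)^\Gamma$, it generates $I(F)^\Gamma$.

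If $\kappa(F)=0$, then $R_{12}(F)\neq0$, so $D_m(F)=R_m(F)$ is a line. For $\lambda\in\Gamma$, form the threefold $(F\times C)/\langle\lambda\rangle$ as in Subsection \ref{proofmain}. It has Kodaira dimension zero, and such threefolds have $P_N=1$ by \cite{Ka2,Mo}. Hence $\lambda$ acts trivially on $R_m(F)$. Again $D_m(F)^\Gamma$ generates $I(F)^\Gamma=\C$.

Theorem \ref{criterion} now shows that $|mK_X|$ induces the Iitaka fibration.

Conversely, let $r\in\{32,27,25,7,11,13,17,19\}$. There is a K3 surface $S$ with an automorphism $\lambda$ of order $r$ acting on $H^0(S,K_S)$ by a primitive $r$-th root of unity \cite{MO}. Let $\langle\lambda\rangle$ act freely by translations on an abelian variety $K$ of dimension $n-2$. Then $(S\times K)/\langle\lambda\rangle$ is an $n$-fold with Albanese fiber $S$ and index $r$. So a multiple which works for all $X$ is divisible by each of these $r$, and hence by $N$.\qed

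\begin{thebibliography}{CCCJ}

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. D. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BC]{BC} C. Birkar, J. A. Chen, \emph{Varieties fibred over abelian varieties with fibres of log general type}, Adv. Math. 270 (2015).

\bibitem[CHL]{CHL} G. Chen, J. Han, J. Liu, \emph{On effective log Iitaka fibrations and existence of complements}, Int. Math. Res. Not. (2024).

\bibitem[CCCJ]{CCCJ} J.-J. Chen, J. A. Chen, M. Chen, Z. Jiang, \emph{On quint-canonical birationality of irregular threefolds}, Proc. London Math. Soc. 122 (2021).

\bibitem[CH1]{CH1} J. A. Chen, C. D. Hacon, \emph{Pluricanonical maps of varieties of maximal Albanese dimension}, Math. Ann. 320 (2001).

\bibitem[CH2]{CH2} J. A. Chen, C. D. Hacon, \emph{Pluricanonical systems on irregular 3-folds of general type}, Math. Z. 255 (2007).

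\bibitem[CCH]{CCH} N. Chen, B. Church, F. Hao, \emph{Nowhere vanishing holomorphic one-forms and fibrations over abelian varieties}, arXiv:2306.15064.

\bibitem[HMX1]{HMX1} C. D. Hacon, J. McKernan, C. Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013).

\bibitem[HMX2]{HMX2} C. D. Hacon, J. McKernan, C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).

\bibitem[J]{J} Z. Jiang, \emph{Cohomological support loci and pluricanonical systems on irregular varieties}, arXiv preprint, 2021.

\bibitem[JLT]{JLT} Z. Jiang, M. Lahoz, S. Tirabassi, \emph{On the Iitaka fibration of varieties of maximal Albanese dimension}, Int. Math. Res. Not. (2013).

\bibitem[JS]{JS} Z. Jiang, H. Sun, \emph{Cohomological support loci of varieties of Albanese fiber dimension one}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[KU]{KU} T. Katsura, K. Ueno, \emph{On elliptic surfaces in characteristic $p$}, Math. Ann. 272 (1985).

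\bibitem[Ka1]{Ka1} Y. Kawamata, \emph{Minimal models and the Kodaira dimension of algebraic fiber spaces}, J. Reine Angew. Math. 363 (1985).

\bibitem[Ka2]{Ka2} Y. Kawamata, \emph{On the plurigenera of minimal algebraic 3-folds with $K\equiv0$}, Math. Ann. 275 (1986).

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[La]{La} C.-J. Lai, \emph{Varieties fibered by good minimal models}, Math. Ann. 350 (2011).

\bibitem[LW]{LW} Z. Liu, P. Wang, \emph{On irregular threefolds of Kodaira dimension two}, arXiv:2610.34955.

\bibitem[LPS]{LPS} L. Lombardi, M. Popa, C. Schnell, \emph{Pushforwards of pluricanonical bundles under morphisms to abelian varieties}, J. Eur. Math. Soc. 22 (2020).

\bibitem[MO]{MO} N. Machida, K. Oguiso, \emph{On K3 surfaces admitting finite non-symplectic group actions}, J. Math. Sci. Univ. Tokyo 5 (1998).

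\bibitem[Mo]{Mo} D. R. Morrison, \emph{A remark on Kawamata's paper ``On the plurigenera of minimal algebraic 3-folds with $K\equiv0$''}, Math. Ann. 275 (1986).

\bibitem[O1]{O1} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\mathbb Q$-pairs}, preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Log abundance in characteristic zero}, preprint, September 2026.

\bibitem[O3]{O3} OpenAI, \emph{Uniform pluricanonical Iitaka fibrations}, preprint, October 2026. See also arXiv:2612.25064.

\bibitem[O4]{O4} OpenAI, \emph{Uniform log Iitaka fibrations and bounded moduli denominators}, preprint, October 2026.

\bibitem[PP]{PP} G. Pareschi, M. Popa, \emph{Regularity on abelian varieties I}, J. Amer. Math. Soc. 16 (2003).

\bibitem[X]{X} G. Xiao, \emph{Bound of automorphisms of surfaces of general type}, I, Ann. of Math. 139 (1994); II, J. Algebraic Geom. 4 (1995).

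\end{thebibliography}
\end{document}
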